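\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\E}{\operatorname{E}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Vs}{V_{\mathsf{sp}}}
\newcommand{\Vd}{V_{\mathsf{den}}}
\newcommand{\Cm}{C_{\mathsf{main}}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\nb}{\bar\nu}

\title{Deterministic $(\Delta+1)$ Coloring in\\ $O(\log\log\Delta)$ Semi-Streaming Passes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic semi-streaming algorithm that colors any graph of maximum degree $\Delta$ with $\Delta+1$ colors in $O(\log\log\Delta)$ passes. It was open whether a sublogarithmic number of passes suffices. The bound is an exponential improvement on the $O(\log\Delta\log\log\Delta)$ passes of Assadi, Chakrabarti, Ghosh, and Stoeckl [PODS'23], and on the $O(\sqrt{\log\Delta})$ passes that Chechik, Chen, and Zhang [ICALP'26] need for $O(\Delta)$ colors.

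The algorithm builds on the method of Chang, Fischer, Ghaffari, Uitto, and Zheng [PODC'19]: partition both the vertices and the colors, color the parts in memory, and recurse on a left-over set. We control the left-over set through its largest eigenvalue instead of its maximum degree, and we give a deterministic way to save colors on locally sparse graphs. All computation fits in $\tO(n)$ bits, but it takes exponential time.
\end{abstract}

\section{Introduction, Related Work, and Our Result}

We study how many passes over the edges of a graph a deterministic algorithm needs in order to find a $(\Delta+1)$-coloring. This section describes the model, the earlier bounds, and our result. Section~\ref{sec:overview} lists the known tools and explains the new ingredients.

\paragraph{Model.}
In the \emph{semi-streaming} model~\cite{FKMSZ}, the edges of a simple $n$-vertex graph $G=(V,E)$ of maximum degree $\Delta$ arrive in an adversarial order. In each \emph{pass} the algorithm sees every edge once. It has $\tO(n)=O(n\poly\log n)$ bits of memory. It must output a map $\phi:V\to[\Delta+1]$ under which no edge is monochromatic.

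\paragraph{State of the Art.}
With randomness one pass is enough, by the palette sparsification theorem of Assadi, Chen, and Khanna~\cite{ACK}. Assadi, Chen, and Sun~\cite{ACS} proved that a deterministic one-pass algorithm needs $\exp(\Delta^{\Omega(1)})$ colors. They also gave deterministic algorithms with $O(\Delta^2)$ colors in two passes and $O(\Delta)$ colors in $O(\log\Delta)$ passes. Assadi, Chakrabarti, Ghosh, and Stoeckl~\cite{ACGS} asked how many passes are needed for $\Delta+1$ colors, and proved an upper bound of $O(\log\Delta\log\log\Delta)$. To our knowledge this is still the best bound for the problem.

Recently, Chechik, Chen, and Zhang~\cite{CCZ} obtained $(1+\delta)\Delta$ colors in $O(\delta^{-1}\sqrt{\log\Delta})$ passes for constant $\delta>0$, and noted that the pass complexity of $(\Delta+1)$-coloring remains open. Their work is the closest to ours. It uses the vertex and color partitioning of Chang et al.~\cite{CFGUZ} (which extends that of Parter~\cite{Parter}), in the derandomized form of Czumaj, Davies, and Parter~\cite{CDP}. It relies on the $\delta\Delta$ spare colors throughout.

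\paragraph{Our Result.}
We show that no spare colors are needed for a sublogarithmic, and in fact doubly logarithmic, number of passes.

\begin{theorem}\label{thm:main}
There is a deterministic streaming algorithm that computes a $(\Delta+1)$-coloring in $O(\log\log\Delta)$ passes, using $\tO(n)$ bits of memory.
\end{theorem}

The proof has two main parts. Section~\ref{sec:sparse} colors the locally sparse vertices, and Section~\ref{sec:dense} colors the dense ones and completes the proof. Both use the partitioning developed in Section~\ref{sec:partition}.

The algorithm is uniform, and the memory bound includes all work space. It uses exhaustive search, so unlike the algorithm of~\cite{ACGS} it does not run in polynomial time. We do not treat list coloring or edge deletions. We also prove no matching lower bound: it remains possible that a constant number of passes suffices.

\section{Technical Overview: Tools and New Ingredients}\label{sec:overview}

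\paragraph{Notation and Conventions.}
One pass computes $\Delta$. We assume that $\Delta\ge\log^{100}n$ and that $\Delta$ exceeds a large constant, since otherwise we can store $G$. We fix
\[
\epsilon=1/\log\Delta,\qquad \eta=\epsilon^{30},\qquad Q_0=\lfloor\eta\Delta\rfloor,\qquad \Lambda=\Delta^{20\kappa},
\]
where $\kappa>0$ is a small constant. A quantity is \emph{negligible} if it is at most $n\Delta^{-c+O(\kappa)}$, where $c>0$ and the hidden constant do not depend on $\kappa$. The symbol $\nu$ denotes a negligible quantity that may change from line to line. Thus $\Lambda^{O(1)}\nu$ and $\sqrt{n\nu}$ are negligible. Only finitely many such exponents occur in the paper, and we choose $\kappa$ last, so small that always $\nu\le n/\Lambda$.

To \emph{defer} a vertex is to uncolor it and remove it until the final clean-up. A \emph{weight} is a vector $w$ with entries in $[0,1]$, and $w(S)=\sum_{v\in S}w_v$. A family is \emph{small} if it has at most $2^{n/\Delta^{1/3}}$ members. Families are never stored. Each member has an $\tO(n)$-bit index from which it can be evaluated in $\tO(n)$ space. Appendix~\ref{app:tools} comments on the arithmetic.

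Let $A$ be the adjacency matrix of a multigraph. A vector $d$ is a \emph{budget} for $A$ if $A\preceq\diag(d)$, that is, $f^TAf\le\sum_v d_vf_v^2$ for all $f$. The degrees form a budget. Since $A$ is nonnegative, a budget stays valid when vertices or edges are deleted. Norms are Euclidean or spectral, and $x^+=\max\{x,0\}$.

\subsection{Tools}

\paragraph{Deterministic Summaries.}
We use two summaries obtained by the merge-and-reduce technique~\cite{BCEG,McG}. The second is a variant of spectral sparsification~\cite{BSS}. The next three lemmas are proved in Appendix~\ref{app:tools}.

\begin{lemma}[Sampling]\label{lem:sample}
Consider a stream of $\poly(n)$ items of $\poly\log n$ bits each, with nonnegative masses of total $M$. Consider at most $2^\ell$ functions from items to $[-1,1]$, where $\ell\ge1$. One pass computes a summary of $\tO(\ell/\delta^2)$ bits that gives the mass-weighted sum of each function within $\pm\delta M$.
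\end{lemma}

\begin{lemma}[Sparsification]\label{lem:sparsify}
Let $B$ be the adjacency matrix of a streamed multigraph on a vertex set $U$, with nonnegative edge weights and $\|B\|\le1$. One pass with $\tO(|U|/\delta^2)$ bits computes a symmetric matrix $B'$ with $\|B-B'\|\le\delta$.
\end{lemma}

\paragraph{Local Rounding.}
A local random process on a stored graph can be derandomized without any pass.

\begin{lemma}\label{lem:round}
Suppose a random set $L\subseteq V$ is determined by stored data and by independent variables, one per vertex, and that an outcome is described by $\tO(n)$ bits. Suppose each variable affects the membership of at most $\Delta^{0.05}$ vertices, and $\Pr[v\in L]\le p_v$ for known $p_v$. Then for any small family of weights we can find an outcome with $w(L)\le\sum_vp_vw_v+\nu$ for every $w$ in the family.
\end{lemma}

\paragraph{Sparse and Dense Vertices.}
We use a sparse--dense decomposition in the style of~\cite{Reed,HSS,ACK}. As in the colorful matchings of~\cite{ACK}, some non-adjacent pairs in each almost-clique will share a color. We merge each such pair into one vertex and keep parallel edges. See Appendix~\ref{app:acd} for the proof.

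\begin{lemma}[Decomposition]\label{lem:acd}
In $O(1)$ passes we can compute a set $\Vs\subseteq V$, merge disjoint non-adjacent pairs outside $\Vs$, and partition the resulting set $\Vd$ of vertices outside $\Vs$ into \emph{groups}, such that the following holds.
\begin{enumerate}
\item For each $z\in\Vs$, the set $N(z)\cap\Vs$ contains fewer than $(1-\epsilon^2/12)\Delta^2$ ordered adjacent pairs.
\item Each group $K$ has $(1-4\epsilon)\Delta\le|K|\le\Delta$, and each of its vertices has at most $2\epsilon\Delta$ edges leaving $K$.
\item If $\operatorname{ext}(K)$ edges leave $K$, then $|K|+\operatorname{ext}(K)/|K|\le\Delta+1$.
\end{enumerate}
\end{lemma}

\paragraph{Clean-up.}
It is enough to color all but a polynomially small fraction of the vertices. The proof, in Appendix~\ref{app:cleanup}, refines palettes using the linear slack estimate of~\cite{ACGS}. A similar statement with spare colors appears in~\cite{CCZ}.

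\begin{lemma}[Clean-up]\label{lem:cleanup}
Any proper partial $(\Delta+1)$-coloring with at most $n/\Delta^{\kappa/2}$ uncolored vertices can be completed in $O(1)$ passes.
\end{lemma}

\subsection{The New Ingredients, in Brief}

The algorithm of~\cite{CFGUZ} sends the vertices to random parts and gives each part its own colors. It colors every part on one machine, and recurses on a left-over set $L$ of smaller degree. The analysis uses that \emph{every} vertex has about its expected degree in its part. A deterministic streaming algorithm cannot afford to check this for many candidate partitions. So some vertices will fail, and the input may decide which ones. We put them in $L$.

\paragraph{Ingredient 1 --- A Spectral Bound on the Left-over Set.}
In $O(1)$ passes we can find a partition in which each of $2^{n/\Delta^{1/3}}$ prescribed averages is at most its expectation, up to a negligible error. This does not bound the maximum degree of $G[L]$. It does bound the largest eigenvalue. The reason is that the adjacency matrix has few large eigenvalues, so few averages suffice to detect any dense spot in $L$. Each level of the recursion uses fresh colors. This avoids the search for a color missing from a neighborhood, which is the obstacle to $O(\log\log\Delta)$ passes pointed out in~\cite{CCZ}.

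\paragraph{Ingredient 2 --- Saving Colors along Chains of Parts.}
A part of degree $t$ may need $t+1$ colors, so partitioning wastes colors. Randomized algorithms compensate on sparse graphs through neighbors that happen to share a color. Averages over edges do not capture this effect, and the parts could all be unions of cliques even though $G$ is sparse. We therefore store $O(\log\Delta)$ overlapping partitions, arranged along the coordinates of a hypercube. If all of them look like unions of cliques, then adjacency propagates along chains of parts, and $G$ has a dense neighborhood. Otherwise the stored graphs have uneven degrees or many induced paths, and either one saves colors.

\paragraph{Ingredient 3 --- Exact Accounting in Almost-Cliques.}
The saving lets us reserve $Q_0$ colors that no sparse vertex uses. We color each group with the other colors until about $Q_0$ vertices remain, and charge every color that the group loses to its external edges. What remains has slack, and on such instances the recursion converges doubly exponentially.

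\section{Deterministic Graph Partitioning}\label{sec:partition}

\subsection{Partitions with Prescribed Averages}

\paragraph{Terms and Tests.}
Suppose each of a set of \emph{nodes} is to get a label from its own set of $\poly(\Delta)$ labels. A \emph{term} is a nonnegative function $F$ of the labels of one or two nodes. There are $\poly(n)$ terms, each generated by an edge of the stream or from memory. For example, an edge may generate the indicator that its endpoints have equal labels. A \emph{test} $w$ replaces each term $F$ by a function $F^w$ of the same labels with $0\le F^w\le F$. Expectations refer to independent uniform labels, and $M=\sum_F\E F$. We allow a few nodes to get no label, written $\bot$. Terms involving such a node count as zero.

\begin{lemma}[Partitioning]\label{lem:partition}
Suppose there are at most $n_0$ nodes, where $\sqrt\Delta\le n_0=O(n)$, and at most $2^{n_0/\Delta^{0.1}}$ tests. In $O(1)$ passes we can label all but $O(n_0/\Delta^{0.01})$ nodes so that every test satisfies
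\[
\textstyle\sum_FF^w\le\sum_F\E F^w+O(M/\Delta^{0.01}).
\]
\end{lemma}

\begin{proof}
Add the test $F^w=F$. Let $k=2^{\lfloor0.01\log\Delta\rfloor}$ and $\ell=\lceil n_0/\Delta^{0.1}\rceil$. Represent a label by a number with $O(1)$ digits in base $k$, reduced modulo the number of labels. With enough digits, this raises the probability of each label by a factor of at most $1+1/\Delta$.

We fix one digit of all nodes at a time. Let $m_F$ be the expectation of $F$ given the digits fixed so far, and let $M'=\sum_Fm_F$. One pass computes, for each node, the sum of $m_F$ over its terms. The at most $2n_0/k$ nodes whose sum exceeds $kM'/n_0$ get $\bot$. This increases no test sum.

Let $S_w$ be the current conditional expectation of $\sum_FF^w$, and let $S_w(z)$ be its value once the next digits are set to $z$. The contribution of $F$ to $S_w(z)$ lies in $[0,k^2m_F]$. So changing one coordinate of $z$ changes $S_w(z)$ by at most $k^3M'/n_0$. By McDiarmid's inequality, for uniform $z$,
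\[
\big(\E\,(S_w(z)-S_w)^{2\ell}\big)^{1/2\ell}=O\big(k^3M'\sqrt{\ell/n_0}\big)=O(M'/k^2).
\]
This moment is the same when $z$ is only $4\ell$-wise independent, and such a $z$ has a seed of $O(\ell\log n)$ bits. By Markov's inequality, $S_w(z)>S_w+M'/k$ has probability at most $4^{-\ell}$. Hence some seed has $S_w(z)\le S_w+M'/k$ for all tests.

Apply Lemma~\ref{lem:sample} to the terms, with masses $m_F$ and $\delta=k^{-3}$. For each pair of a test and a seed, use the function that maps $F$ to its contribution to $S_w(z)-S_w$, divided by $k^2m_F$. This takes $\tO(\ell k^6)=\tO(n)$ bits and estimates every difference within $M'/k$. Choose a seed for which all estimates are at most $2M'/k$. Then every $S_w$, and also $M'$, grows by at most $3M'/k$. There are $O(1)$ digits, so the lemma follows.
\end{proof}

In all applications $M\le n\poly\log\Delta$, so the errors are negligible. We also need a version with distinct labels. It plays the role of the synchronized color trial of distributed coloring; see, e.g.,~\cite{HKNT}.

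\begin{lemma}[Distinct Labels]\label{lem:inject}
Suppose the nodes are divided into classes. Class $i$ has a common set of $m_i\in[\sqrt\Delta,\Delta]$ labels and at most $m_i$ nodes, and $\sum_im_i=O(n)$. Suppose no term involves two nodes of one class, $M\le n\poly\log\Delta$, and the family of tests is small. In $O(1)$ passes we can label all but $\nu$ nodes, with distinct labels within each class, so that every test satisfies $\sum_FF^w\le\sum_F\E F^w+\nu$.
\end{lemma}

\begin{proof}
Let $b=\lceil\Delta^{0.1}\rceil$. Drop fewer than $b$ labels and nodes from each class so that $b$ divides $m_i$. Expectations grow by a factor $1+O(\Delta^{-0.4})$. Add dummy nodes until class $i$ has exactly $m_i$ nodes. Let $m=\sum_im_i$, and split each label set into blocks of size $b$.

First assign a block to each node by Lemma~\ref{lem:partition}, replacing terms and tests by their expectations given the blocks. For each ordered pair of distinct nodes in a class, add the term $\one[\text{same block}]/b$, and test the sum of these terms. Its expectation is at most $m$. If block $j$ receives $s_j$ nodes, we get $\sum_js_j(s_j-1)\le b(m+\nu)$ and $\sum_js_j\ge m-\nu$. Therefore $\sum_j(s_j-b)^2\le m+3b\nu$. There are $m/b$ blocks, so $\sum_j|s_j-b|$ is negligible by Cauchy--Schwarz. Give $\bot$ to the surplus nodes of each block, and distinct positions in the block to the others.

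Now apply Lemma~\ref{lem:partition} with the blocks as nodes, $n_0=\Theta(n/b)$, and cyclic shifts of the positions as labels. Under uniform shifts, each original node is uniform in its block and the two nodes of a term are independent. So the expectations are the quantities bounded in the first step. The blocks that get $\bot$ contain $\nu$ nodes.
\end{proof}

\subsection{Controlling the Left-over Set}

Suppose each vertex $v$ is left over ``with probability $y_v$'', as measured by a certain family of weights. We show that its budget then shrinks by the factor $y_v$.

\begin{lemma}[Left-over Set]\label{lem:leftover}
Let $A$ be a streamed multigraph on $U$, with degrees at most $\Delta$ and multiplicities at most $4$. Let $d$ be a budget with all $d_v\ge\Delta/\Lambda$, let $B_{uv}=A_{uv}/\sqrt{d_ud_v}$, and let $\mu\in[1/\Lambda,1/2]$. One pass stores $\tO(|U|/\mu^4)$ bits that define a family $\cG\subseteq[0,\Lambda^2]^U$ with $|\cG|\le2^{n/\Delta^{0.46}}$ and the following property. If $L\subseteq U$ and $y\in[\mu,1]^U$ satisfy
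\begin{equation}\label{eq:spread}
\textstyle\sum_{v\in L}g_v^2/y_v\le\|g\|^2+\nu\qquad\text{for all }g\in\cG,
\end{equation}
then we can defer $\nu$ vertices of $L$ so that $(1+\mu)y_vd_v$ is a budget on the rest of $L$.

If all $y_v\ge1-2\beta$, where $\mu\le\beta\le1/100$, then \eqref{eq:spread} is needed only for those $g$ with $g^T(I-B)g\le4\beta\|g\|^2$.
\end{lemma}

\begin{proof}
\noindent\textbf{i) The Family.}
As in subspace enumeration~\cite{ABS}, we use that few eigenvalues are large. We have $\|B\|\le1$ and $\|B\|_F^2\le4n\Lambda^2/\Delta$, and the row sums of $B$ are at most $\Lambda$. Compute $B'$ by Lemma~\ref{lem:sparsify} with $\delta=\mu^2/40$. Let $R=\psi(B')$, where
\[
\psi(x)=\frac{x^{2j+1}}{x^{2j}+(4\delta)^{2j}},\qquad j=\lceil\log\Delta\rceil.
\]
Since $|\psi(x)-x|\le4\delta$, we have $\|R-B\|\le5\delta$. By Weyl's inequality, at most $\|B\|_F^2/\delta^2$ eigenvalues of $B'$ exceed $2\delta$ in absolute value. On the others $|\psi|\le\Delta^{-2}$. Hence $\|R\|_F^2\le n/\Delta^{0.9}$. Let $\cG$ consist of the vectors $\Lambda\sqrt\Delta\,R\one_S$ with $|S|\le3n/\sqrt\Delta$, with entries clipped to $[0,\Lambda^2]$.

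Given $p\in[0,\Lambda]^U$, put each $v$ in $S$ independently with probability $p_v/(\Lambda\sqrt\Delta)$; this is Maurey's sampling argument. Then $\E|S|\le n/\sqrt\Delta$ and $\E\|R(\Lambda\sqrt\Delta\one_S-p)\|^2\le\Lambda^2\sqrt\Delta\|R\|_F^2$. Clipping does not increase the distance to $Bp\in[0,\Lambda^2]^U$. So by Markov's inequality some $g\in\cG$ has
\begin{equation}\label{eq:net}
\|g-Bp\|\le5\delta\|p\|+\sqrt{n/\Delta^{0.3}}.
\end{equation}

\noindent\textbf{ii) Bounded Vectors.}
Let $f\in[0,1]^U$ be supported on $L$, and let $a^2=\sum_vy_vf_v^2$. We show that
\begin{equation}\label{eq:bounded}
f^TBf\le(1+\mu/2)a^2+\nu.
\end{equation}
Write $|g|_*^2=\sum_{v\in L}g_v^2/y_v$. Then $f^Tg\le a|g|_*$, $|g|_*\le\|g\|/\sqrt\mu$, and $\|f\|\le a/\sqrt\mu$. For $p\in\{f,Bf\}$, combining \eqref{eq:spread} and \eqref{eq:net} gives $|Bp|_*\le\|Bp\|+\xi$, where $\xi=\mu a/4+\sqrt\nu$. Let $s=\|Bf\|$. Then $s^2=f^TB^2f\le a(s+\xi)$, so $s\le a+\xi$. Hence $f^TBf\le a(s+\xi)\le a^2+2a\xi$, which gives \eqref{eq:bounded}.

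For the last sentence of the lemma, note that \eqref{eq:bounded} is trivial if $f^TBf\le a^2$ or $\|f\|^2\le n/\Delta^{0.2}$. Otherwise $f^T(I-B)f\le2\beta\|f\|^2$. Then both $h\in\{Bf,B^2f\}$ have $h^T(I-B)h\le2\beta\|f\|^2$ and $\|h\|\ge(1-2\beta)^2\|f\|$. The two vectors $g$ used above are within $6\delta\|f\|\le\beta^2\|f\|$ of these. So they satisfy $g^T(I-B)g\le4\beta\|g\|^2$.

\medskip\noindent\textbf{iii) Removing Small Dense Spots.}
Let $f\in[0,1]^L$ maximize $f^TBf-(1+3\mu/4)a^2+(2/\Delta)\sum_vf_v$. The maximum is nonnegative, so $a^2$ is negligible by \eqref{eq:bounded}. Thus $Z=\{v:f_v=1\}$ has negligible size. At each $v\in L\setminus Z$ the partial derivative is at most zero:
\[
(Bf)_v+1/\Delta\le(1+3\mu/4)y_vf_v.
\]
In particular $f_v>0$. Summing $2x_ux_v\le x_u^2f_v/f_u+x_v^2f_u/f_v$ over the edges, with weights $B_{uv}$, gives $B[L\setminus Z]\preceq(1+3\mu/4)\diag(y)$. The algorithm defers a smallest set $Z'$ with $B'[L\setminus Z']\preceq(1+3\mu/4)\diag(y)+\delta I$. Then $|Z'|\le|Z|$ and $B[L\setminus Z']\preceq(1+\mu)\diag(y)$.
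\end{proof}

A budget does not bound the degrees. The next lemma gives priorities under which a stored graph behaves as if it did. For a family $\cW$ of at most $2^{n/\Delta^{0.45}}$ weights, let $\cW^*$ be the family of all averages of $\lceil\Delta^{0.1}\rceil$ members, with repetition. This family is small.

\begin{lemma}[Priorities]\label{lem:priority}
Let $H$ be a stored multigraph with at most $n\poly\log\Delta$ edges. Suppose $\sum_{uv\in H}2\sqrt{w_uw_v}\le\sum_vt_vw_v+\nu$ for all $w\in\cW^*$. Then we can find numbers $x_v>0$ such that $\ell_v=\sum_{u:uv\in H}x_u/x_v$ satisfies $\sum_v\ell_vw_v\le\sum_vt_vw_v+\nu$ for all $w\in\cW$.
\end{lemma}

\begin{proof}
Restrict each $x_v$ to $[1/\Delta,2]$. The function $\sum_v(\ell_v-t_v)w_v$ is convex in $\log x$ and linear in $w$. By the minimax theorem, it suffices to give a good $x$ for each $\bar w$ in the convex hull of $\cW$. Take $x_v=(\bar w_v+\Delta^{-0.1})^{1/2}$, so that $\sum_v\ell_v\bar w_v\le\sum_{uv\in H}2x_ux_v$. Sampling from the convex combination gives a random $w\in\cW^*$ with $\E w=\bar w$ and $\E|w_v-\bar w_v|\le\Delta^{-0.05}$. Hence $x_ux_v\le\E\sqrt{w_uw_v}+O(\Delta^{-0.025})$. Sum over the edges and use the hypothesis. An $x$ that is good for all of $\cW$ is then found by exhaustive search.
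\end{proof}

\subsection{Recursive Coloring of Instances with Slack}

A \emph{$(Q,\theta)$-instance} consists of a vertex set $U$ divided into groups, the multigraph $A$ of edges between different groups, a palette of $Q$ colors not used so far, and a budget $d$ for $A$. The degrees in $A$ are at most $\Delta$ and the multiplicities at most $4$. We require that all $d_v\le\theta Q$, and that
\begin{equation}\label{eq:slack}
\sum_{v\in K}\Big(1+\frac{d_v}{\theta Q}\Big)\le Q\qquad\text{for each group }K.
\end{equation}
Note that \eqref{eq:slack} is automatic when $|K|\le Q/2$. The task is to color $A$ properly, with distinct colors within each group.

\begin{lemma}\label{lem:recursion}
Consider a $(Q_0,\sqrt\epsilon)$-instance with $O(n/Q_0)$ groups and all $d_v\ge\Delta^{1-2\kappa}$. In $O(\log\log\Delta)$ passes we can color all but $O(n/\Delta^\kappa)$ of its vertices.
\end{lemma}

\begin{proof}
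As long as $\theta\ge\Delta^{-\kappa}$, we reduce a $(Q,\theta)$-instance in $O(1)$ passes to a $(Q',\theta')$-instance, where $Q'=\lceil\sqrt\theta Q\rceil$ and $\theta'=\theta^{1.1}$. The reduction uses $q=Q-Q'$ colors. Let $\rho=Q'/Q\le2\sqrt\theta$. Call $v$ \emph{high} if $d_v>\theta^{1.2}Q$, and \emph{low} otherwise. Set $y_v=2\theta$ for high $v$ and $y_v=3\rho$ for low $v$, and let $d'_v=2y_vd_v$. Then $d'_v\le\max\{4\theta^{1.5},6\theta^{1.2}\}Q'\le\theta'Q'$.

Compute $\cG$ by Lemma~\ref{lem:leftover} with $\mu=\theta$. Let $\cW$ contain the all-ones weight, the weights $\theta g_v^2/(\Lambda^4y_v)$ for $g\in\cG$, and the restriction of the weight $\frac12(1+d'_v/(\theta'Q'))$ to each union of groups.

\paragraph{Partitioning:}
Consider a group with $|K|>q$. By \eqref{eq:slack} it has $\sum_{v\in K}d_v<\theta QQ'$. So at most $2\theta^{0.3}Q$ of its vertices are high, and at least $Q/2$ are low. Use Lemma~\ref{lem:inject} to permute its low vertices, and put those in the first $|K|-q$ positions into $L$. We test $w(L)$ for $w\in\cW$. Under uniform labels, $v$ joins $L$ with probability $p_v\le2\rho$. For high vertices and in the other groups, $p_v=0$.

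Use Lemma~\ref{lem:inject} again to give the remaining vertices of each group distinct colors out of $q$. In both steps we defer the vertices that get $\bot$. The terms are the indicators that an edge $uv$ is monochromatic, and the tests multiply them by $\sqrt{w_uw_v}$ for $w\in\cW^*$. Since $d$ is a budget, the graph $H$ of monochromatic edges has $O(n)$ edges and satisfies the hypothesis of Lemma~\ref{lem:priority} with $t_v=d_v/q$. Store $H$ and compute $x$. A vertex $v$ with an $H$-neighbor $u$ such that $x_u\ge x_v$ gives up its color and joins $L$. Such a vertex has $\ell_v\ge1$. The remaining coloring is proper, and
\begin{equation}\label{eq:level}
\textstyle w(L)\le\sum_v(p_v+2d_v/Q)w_v+\nu\le\sum_vy_vw_v+\nu\qquad\text{for all }w\in\cW.
\end{equation}

\paragraph{The Left-over Instance:}
By Lemma~\ref{lem:leftover}, $d'$ is a budget on $L$ after $\nu$ deferrals. For a group $K$, consider
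\[
\textstyle\sum_{v\in K}(p_v+2d_v/Q)\big(1+d'_v/(\theta'Q')\big).
\]
If $|K|\le q$, this is at most $4\theta Q\le Q'$. If $|K|>q$, let $s=\sum_{v\in K}d_v/(\theta Q)\le Q-|K|$. The sum is then at most
\[
(|K|-q)+2\theta s+18\rho\theta^{-0.1}s\le|K|-q+s\le Q'.
\]
Apply \eqref{eq:level} to the union of the groups that violate \eqref{eq:slack} in the new instance. It shows that their total excess is negligible, so $\nu$ more deferrals restore \eqref{eq:slack}. In the same way we ensure that $|L|\le3\rho|U|\le\theta^{0.4}|U|$.

\paragraph{Number of Iterations and Memory:}
There are $O(\log\log\Delta)$ iterations. The ratio $|U|/\theta^4$ never increases, so Lemma~\ref{lem:leftover} always uses $\tO(n)$ bits, and at the end $|U|\le n/\Delta^\kappa$. The product of all values of $\theta$ used is at least $\Delta^{-11\kappa}$. So all budgets stay above $\Delta/\Lambda$ and $Q$ stays above $2\sqrt\Delta$, as the lemmas require.
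\end{proof}

\section{Coloring of Sparse Vertices via Overlapping Partitions}\label{sec:sparse}

In this section all graphs and neighborhoods are restricted to $\Vs$. The main step colors a small fraction of the vertices, and lowers the budget by more than the number of colors it uses.

\begin{lemma}[Saving Colors]\label{lem:save}
In $O(1)$ passes we can color a part of $\Vs$ with $q_0\le\Delta/4$ colors and defer $\nu$ vertices, so that the constant $\Delta-q_0-4\eta\Delta$ is a budget on the remaining vertices.
\end{lemma}

\subsection{The Color Saving Algorithm}

\paragraph{Parameters.}
Choose $k=2^r$ so that $t=\Delta/k\in[\epsilon^{-20},2\epsilon^{-20})$. Let
\[
q_0=(3r+1)k,\qquad\beta=q_0/\Delta=\Theta(\epsilon^{19}),\qquad\xi=\epsilon^4,\qquad\gamma=\epsilon^{10}.
\]
Compute $\cG$ by Lemma~\ref{lem:leftover}, with the constant budget $\Delta$ and $\mu=\beta\gamma/12$. Let $\cT$ consist of $\Vs$ and all level sets $\{v:g_v^2>s\}$ for $g\in\cG$. This is a small family. We write $\partial(T)$ for the number of edges between $T$ and $\Vs\setminus T$.

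\paragraph{The Partitions.}
Each vertex gets an \emph{address} $h(v)\in\{0,1\}^r$ and \emph{flips} $b_1(v),\dots,b_{2r}(v)\in\{0,1\}$. Let $i(j)\in[r]$ be congruent to $j$ modulo $r$. Let $h_0(v)=h(v)$, and obtain $h_j(v)$ from $h_{j-1}(v)$ by flipping coordinate $i(j)$ if $b_j(v)=1$.

We define $3r+1$ graphs $H$ on \emph{copies} of the vertices. In each graph the copies are divided into parts. Two copies are adjacent if they lie in the same part and their vertices are adjacent or equal.
\begin{description}
\item[$H^0$:] Each vertex has one copy, and there is one part per address. Set $t_H=t$.
\item[$H^i$ for $1\le i\le r$:] Each vertex has one copy. A part consists of two addresses that differ only in coordinate $i$. Set $t_H=2t$.
\item[$H_j$ for $1\le j\le 2r$:] Each vertex has a \emph{resident} copy at address $h(v)$ and a \emph{visitor} copy at address $h_j(v)$. A part consists of two addresses that differ only in coordinate $i(j)$. Set $t_H=4t$.
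\end{description}
Under uniform choices, a copy has expected degree at most $t_H+1$. For a copy $a$ in $H$, let $\rho(a)=(\deg_H(a)+1)/t_H$. Let $T_H$ be the set of copies in $H$ of the vertices of $T$.

\paragraph{The Walks.}
Fix $T\in\cT$. For $i\in[r]$ and $b\in\{0,1\}$, call an edge inside $T$ an \emph{$(i,b)$-edge} if the addresses of its endpoints are equal ($b=0$) or differ exactly in coordinate $i$ ($b=1$). Let $\delta_{i,b}(z)$ count the $(i,b)$-edges at $z$. Define a matrix on $T$ by
\[
M_{i,b}(z,z')=1/\max\{t,\delta_{i,b}(z),\delta_{i,b}(z')\}
\]
if $zz'$ is an $(i,b)$-edge, and $0$ otherwise. It is symmetric, and its row sums are at most $1$. Let
\[
p_j(v,z)=\big(M_{i(1),b_1(v)}\cdots M_{i(j),b_j(v)}\big)(v,z),\qquad W=\prod_{i=1}^r\frac{M_{i,0}+M_{i,1}}2.
\]
Note that $p_j(v,z)\le\one[h_j(v)=h(z)]/t$. For uniform flips, $\E p_r=W$ and $\E p_{2r}=W^2$. All row and column sums of $W$ are at most $1$. Only one sequence of $r$ flips leads from $h(v)$ to $h(z)$, so every entry of $W$ is at most $2^{-r}/t=1/\Delta$.

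\paragraph{Choosing the Partitions.}
We require the following for every $T\in\cT$.
\begin{description}
\item[i) Degrees:] $\sum_{a\in T_H}\rho(a)\le(1+2/t)|T_H|+\nu$ for each $H$.
\item[ii) Boundary:] In each of $H^0,\dots,H^r$, at most $2\partial(T)/k+\nu$ edges leave $T$.
\item[iii) Walks:] $\sum_{v\in T}\sum_{z\in N(v)\cap T}p_j(v,z)\le\sum_{v\in T}\sum_{z\in N(v)\cap T}W^{j/r}(v,z)+\nu$ for $j\in\{r,2r\}$.
\end{description}
First choose the addresses by Lemma~\ref{lem:partition}. There is a term for each edge, each $H$, and each pair of copies of the two endpoints. It is the probability, over the flips, that these copies share a part. The tests give ii), and they give i) in expectation over the flips. Store $H^0,\dots,H^r$. They determine the matrices $M_{i,b}$ for every $T$.

Then choose the flips by Lemma~\ref{lem:partition}. The indicators that two copies share a part give i). For iii), each ordered edge $(v,z)$ generates the term $\one[h_j(v)=h(z)]$, which has expectation $1/k$. The test for $T$ replaces it by $p_j(v,z)$ if $v,z\in T$, and by $0$ otherwise. Store $H_1,\dots,H_{2r}$. By i) for $T=\Vs$, the stored graphs have $\tO(n)$ edges.

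A vertex that gets $\bot$ is deferred at the end. Until then, we treat each of its copies that lacks an address as an isolated vertex in an arbitrary part, and we set $p_j(v,\cdot)=0$.

\paragraph{Coloring the Parts.}
Give each $H$ its own $k$ colors, divided equally among its parts. For each color, order the copies in its part at random, ignoring the copies of degree above $\Delta^{0.01}$. A copy is a \emph{local minimum} if it precedes all its neighbors. A copy is \emph{selected} if each of its earlier neighbors is adjacent to a local minimum. A selected copy is not adjacent to a local minimum, since that neighbor would be earlier and local minima are non-adjacent. So the selected copies are independent. A vertex takes any color for which one of its copies is selected. Let $L$ be the set of vertices with no color.

\subsection{Analysis of the Color Saving Algorithm}

Call a copy $a$ \emph{light} if $\rho(a)\le2$. Let $P(a)$ be the number of induced paths $a,a',a''$ in $H$ with all three copies light.

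A copy $a$ that is not ignored is a local minimum with probability at least $1/(t_H\rho(a))$, as in the Caro--Wei bound. For a path counted by $P(a)$, consider the event that $a'',a',a$ come first, in this order, in the union of their closed neighborhoods. It has probability at least $(24t)^{-3}$. In this event $a''$ is a local minimum and $a'$ is the only earlier neighbor of $a$, so $a$ is selected. Also $a''$ is the first neighbor of $a'$, so all these events are disjoint. Therefore $t_H\Pr[a\text{ is selected}]$ is at least
\[
\sigma(a)=2-\rho(a)+\underbrace{\frac{(1-\rho(a))^2}{1+\rho(a)}+\frac{P(a)}{24^3t^2}}_{\Gamma(a)}.
\]
Here we used that $2-\rho+(1-\rho)^2/(1+\rho)=(3-\rho)/(1+\rho)\le1/\rho$. The bound also holds for ignored copies, which have $\sigma(a)<0$.

Let $\bar\sigma(v)\in[-1,4]$ be the average of $\sigma(a)$ over a uniform $H$ and a uniform copy $a$ of $v$ in $H$. The expected number of colors for which $v$ is selected is at least $\beta\bar\sigma(v)$. Different colors are independent, so
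\[
\Pr[v\in L]\le e^{-\beta\bar\sigma(v)}\le1-\beta\bar\sigma(v)+16\beta^2.
\]
Generate the orders by independent ranks. Selection depends only on ranks within distance $3$, so Lemma~\ref{lem:round} applies. Write $\Gamma(T)=\sum_H\sum_{a\in T_H}\Gamma(a)$. Using i), we obtain a coloring with
\begin{equation}\label{eq:score}
|T\cap L|\le\big(1-\beta+2\beta/t+16\beta^2\big)|T|-\frac{\beta\,\Gamma(T)}{2(3r+1)}+\nu\qquad\text{for all }T\in\cT.
\end{equation}
The next claim is the only place where we use sparsity.

\begin{claim}\label{claim:gain}
If $T\in\cT$ and $\partial(T)\le\xi\Delta|T|$, then $\Gamma(T)\ge\xi^2|T|-\nu$.
\end{claim}

\begin{proof}
We may assume that $|T|/t$ exceeds the errors in i)--iii) and the number of vertices that got $\bot$, since otherwise $|T|$ is negligible. Suppose that $\Gamma(T)<\xi^2|T|$. We find a dense neighborhood.

\paragraph{Degrees Are Nearly Regular.}
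By i) and Cauchy--Schwarz, each $H$ has
\begin{equation}\label{eq:regular}
\textstyle\sum_{a\in T_H}|\rho(a)-1|\le\big(\Gamma(T)\sum_{a\in T_H}(1+\rho(a))\big)^{1/2}=O(\xi|T|).
\end{equation}
Applying this to $H^0$ and $H^i$, and using ii), gives $\sum_{z\in T}|\delta_{i,b}(z)-t|=O(\xi t|T|)$. On an $(i,b)$-edge we have $M_{i,b}(z,z')\ge\frac1t-(\frac1t-\frac1{\delta_{i,b}(z)})^+-(\frac1t-\frac1{\delta_{i,b}(z')})^+$. Summing over ordered edges,
\begin{equation}\label{eq:leak}
\sum_{z,z'}M_{i,b}(z,z')\ge\sum_{z\in T}\Big(\frac{\delta_{i,b}(z)}t-2\Big(\frac{\delta_{i,b}(z)}t-1\Big)^+\Big)\ge(1-O(\xi))|T|.
\end{equation}

\paragraph{Walks Stay in the Neighborhood.}
Each $v\in T$ that did not get $\bot$ owns one unit of mass, initially placed at $v$. Step $j$ moves this mass by the matrix $M_{i(j),b_j(v)}$. We discard some mass along the way, so that the mass of $v$ always lies in $N(v)\cup\{v\}$. After step $j$, the mass of $v$ at $z$ is at most $p_j(v,z)\le1/t$.

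Suppose $v$ has mass at $z$ just before step $j$. Then $h(z)=h_{j-1}(v)$, so the visitor $v$ is adjacent to the resident $z$ in $H_j$. The total mass at $z$ is therefore at most $\max\{1,4\rho(z)\}$, where $\rho(z)$ refers to the resident in $H_j$. In step $j$ we lose mass in five ways, in this order. Lightness refers to $H_j$.
\begin{enumerate}
\item We discard the mass whose owner's visitor is not light. By \eqref{eq:regular} this is $O(\xi|T|)$.
\item We discard the mass at residents that are not light. As $4\rho\le8(\rho-1)$ for $\rho>2$, this is $O(\xi|T|)$. Each vertex now holds mass at most $8$.
\item The move loses mass where a row sum is below $1$. By \eqref{eq:leak} this is $O(\xi|T|)$. There are two matrices, so each vertex receives mass at most $16$.
\item We discard the mass that arrives at residents that are not light. This is $O(\xi|T|)$.
\item We discard the mass of $v$ that moved from $z$ to some $z'\notin N(v)\cup\{v\}$. This needs $j\ge2$, so each triple $(v,z,z')$ carries mass at most $1/t^2$. The visitor $v$ and the residents $z,z'$ form an induced path of light copies. So the loss is at most $24^3\Gamma(T)=O(\xi|T|)$.
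\end{enumerate}
The total loss is $O(r\xi|T|)$. After any step, at most $1/t$ of the mass of $v$ is at $v$ itself. By iii), for some $\alpha=O(r\xi)=O(\epsilon^3)$,
\begin{equation}\label{eq:closed}
\sum_{v}\sum_{z\in N(v)}W(v,z)\ge(1-\alpha)|T|\qquad\text{and}\qquad\sum_{v}\sum_{z\in N(v)}W^2(v,z)\ge(1-\alpha)|T|.
\end{equation}

\paragraph{Counting Triangles.}
Give the triple $(v,z,z')\in T^3$ the value $W(v,z)W(z,z')\le\Delta^{-2}$. By \eqref{eq:closed}, the triples with $vz'\in E$ have total value at least $(1-\alpha)|T|$. The entries of $W$ on non-edges sum to at most $\alpha|T|$. So the triples with $vz\notin E$ have total value at most $\alpha|T|$, and so do those with $zz'\notin E$. Hence $T$ contains at least $(1-3\alpha)\Delta^2|T|$ ordered triangles. Some $z$ then has at least $(1-3\alpha)\Delta^2$ ordered adjacent pairs of neighbors. This contradicts Lemma~\ref{lem:acd}.
\end{proof}

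\begin{proof}[Proof of Lemma~\ref{lem:save}]
Let $g\in\cG$ satisfy $g^T(I-A/\Delta)g\le4\beta\|g\|^2$, and let $T_s=\{v:g_v^2>s\}$. Then $\sum_{uv\in E}(g_u-g_v)^2\le4\beta\Delta\|g\|^2$, and Cauchy--Schwarz gives
\[
\int_0^{\Lambda^4}\partial(T_s)\,ds=\sum_{uv\in E}|g_u^2-g_v^2|\le3\sqrt\beta\,\Delta\|g\|^2.
\]
We have $3\sqrt\beta/\xi\le1/2$. So the sets with $\partial(T_s)\le\xi\Delta|T_s|$ account for at least half of $\int|T_s|\,ds=\|g\|^2$. Integrate \eqref{eq:score}, using Claim~\ref{claim:gain} and $\xi^2/(2(3r+1))\ge\gamma$. This gives
\[
\textstyle\sum_{v\in L}g_v^2\le y\|g\|^2+\nu,\qquad y=1-\beta-\beta\gamma/3.
\]
By the last sentence of Lemma~\ref{lem:leftover}, after $\nu$ deferrals the set $L$ has the budget $(1+\mu)y\Delta\le\Delta-q_0-\beta\gamma\Delta/4$. Finally, $\beta\gamma/4=\Theta(\epsilon^{29})\ge4\eta$.
\end{proof}

\subsection{Coloring the Remaining Sparse Vertices}

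\begin{lemma}[Halving]\label{lem:halve}
Let $\mu=\eta/100$, and suppose the constant $D\in[\eta^2\Delta,\Delta]$ is a budget for $G[U]$. In $O(1)$ passes we can color a part of $U$ with at most $D/2$ colors and defer $\nu$ vertices, so that $(1/2+4\mu)D$ is a budget on the rest.
\end{lemma}

\begin{proof}
Compute $\cG$ by Lemma~\ref{lem:leftover}. Let $\cW$ contain the all-ones weight and the weights $g_v^2/\Lambda^4$. Let $\tau=\lceil\mu^{-3}\rceil$ and $k=\lfloor D/(2\tau)\rfloor$. We partition $U$ into $k$ parts by Lemma~\ref{lem:partition}, and give each part its own $\tau$ colors. The terms are the indicators that an edge $uv$ lies inside a part, and the tests multiply them by $\sqrt{w_uw_v}$ for $w\in\cW^*$. The graph $H$ of edges inside parts then satisfies the hypothesis of Lemma~\ref{lem:priority} with $t_v=D/k\le2(1+\mu)\tau$. Store $H$, defer the $\nu$ vertices that got $\bot$ or have $H$-degree above $\Delta^{0.01}$, and compute $x$.

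Give each $v$ an independent time, uniform in $[0,1/x_v]$. The vertices with fewer than $\tau$ earlier $H$-neighbors can be colored greedily, and the others form $L$. Given that $v$ has time $s/x_v$, its number of earlier neighbors is a sum of independent indicators, with mean at most $s\ell_v$. If $s\ell_v\le(1-\mu)\tau$, then by Chebyshev's inequality it reaches $\tau$ with probability at most $\mu$. Since $1-z\le1/(4z)$ for $z>0$,
\[
\Pr[v\in L]\le\Big(1-\frac{(1-\mu)\tau}{\ell_v}\Big)^++\mu\le\frac{\ell_v}{4(1-\mu)\tau}+\mu.
\]
By Lemmas~\ref{lem:round} and~\ref{lem:priority}, we find an outcome with $w(L)\le(1/2+3\mu)w(U)+\nu$ for all $w\in\cW$. Now apply Lemma~\ref{lem:leftover}.
\end{proof}

\begin{theorem}\label{thm:sparse}
In $O(\log\log\Delta)$ passes we can color all but $O(n/\Delta^\kappa)$ vertices of $\Vs$ with at most $\Delta+1-Q_0$ colors.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:save}, and let $D_0=\Delta-q_0-4\eta\Delta$. Then apply Lemma~\ref{lem:halve}, each time with fresh colors, until the budget first drops below $\sqrt\epsilon\,Q_0$. This takes $O(\log\log\Delta)$ iterations and at most $D_0/(1-8\mu)\le D_0+\eta\Delta$ colors. Split the remaining vertices arbitrarily into $O(n/Q_0)$ groups of size at most $Q_0/2$. With $Q_0$ fresh colors they form a $(Q_0,\sqrt\epsilon)$-instance, and Lemma~\ref{lem:recursion} applies. In total we use at most $\Delta-2\eta\Delta$ colors.
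\end{proof}

\section{Coloring of Dense Vertices}\label{sec:dense}

Split the palette into a set $\Cm$ of $\Delta+1-Q_0$ colors and $Q_0$ reserved colors. Color $\Vs$ from $\Cm$ by Theorem~\ref{thm:sparse}. We now extend this coloring to most of $\Vd$, keeping the colors within each group distinct. Reserved colors and short recoloring steps inside almost-cliques are known from randomized algorithms; see, e.g.,~\cite{MR,FGHKN,BRW}.

For a group $K$, let $e_K|K|$ be the number of edges from $K$ to other groups. Let $X_K$ be its current set of uncolored vertices, and let $X=\bigcup_KX_K$. We write $\nb=\nu\Delta/n$ for a negligible error per group.

\begin{lemma}\label{lem:dense}
Let $\cW$ be a family of at most $2^{n/\Delta^{0.45}}$ weights on $\Vd$. In $O(\log\log\Delta)$ passes we can extend the coloring using $\Cm$, deferring $\nu$ vertices, so that
\begin{enumerate}
\item[i)] $|X_K|\le\max\{Q_0/2,\;Q_0-e_K/4+\nb\}$ for each group $K$, and
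\item[ii)] $w(X)\le3\eta\,w(\Vd)+\nu$ for each $w\in\cW$.
\end{enumerate}
\end{lemma}

\subsection{Using Up the Main Palette}

In this subsection we prove Lemma~\ref{lem:dense}.

\paragraph{Bounds for Individual Groups.}
Suppose each group has a statistic that is a weighted sum of its own terms. In Lemma~\ref{lem:partition} or~\ref{lem:inject}, we test the sum of the statistic over each of the $2^{O(n/\Delta)}$ sets of groups. The excesses over the expectations then sum to $\nu$. We defer every group in which the excess, or the number of nodes with $\bot$, is above $\Delta\sqrt{\nu/n}$. This defers a negligible number of vertices and only removes conflicts. So we may assume that each such statistic is at most its expectation plus $\nb$. Nodes with $\bot$ do nothing and count as failures.

\paragraph{Loads and Pools.}
For each group $K$ and each $c\in\Cm$ we keep a \emph{load} $b_K(c)$. Initially, $|K|b_K(c)$ is the number of edges from $K$ to sparse vertices of color $c$. Whenever a vertex $z$ of another group proposes $c$, the load grows by $1/|K|$ for each edge from $K$ to $z$. Thus $|K|b_K(c)$ always bounds the number of edges from $K$ to outside vertices of color $c$. One pass after each round updates these $O(n)$ counters.

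The \emph{pool} $P_K$ consists of the $(|\Cm|-|K|)^+=O(\epsilon\Delta)$ colors of smallest initial load. Let $\lambda_K$ be their total initial load. All initial loads together sum to at most $2\epsilon\Delta$, so each pool color has initial load $O(\epsilon)$.

\paragraph{Step 1: One Trial.}
Use Lemma~\ref{lem:inject} to permute each group. The first $|\Cm|-|P_K|$ vertices propose the colors of $\Cm\setminus P_K$, one each. The expected number of conflicts between $K$ and $\Vs$ is the initial load of $\Cm\setminus P_K$. The expected number of conflicts between $K$ and other groups is at most $e_K$. Store all conflicts.

A vertex in conflict with $\Vs$ withdraws. The conflicts between groups form a multigraph on the groups. Orient it so that each out-degree is at most half the degree plus one, and let the tail vertex of each conflict withdraw. All other proposals become colors. By Lemma~\ref{lem:acd}, the sum of $|K|$, $e_K$, and all initial loads of $K$ is at most $|\Cm|+Q_0$. Hence
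\begin{equation}\label{eq:trial}
|X_K|\le Q_0+|P_K|-\lambda_K-e_K/2+\nb.
\end{equation}
In particular $|X_K|=O(\epsilon\Delta)$.

\paragraph{Step 2: Swaps.}
A pool color is \emph{active} if it is not used in $K$ and its load is at most $1/10$. Let $a_K$ be the number of active colors, and let $m_K=\min\{|X_K|,a_K\}$. We run $2J$ rounds, where $J=\lceil2\log(1/\eta)\rceil$.

In a round, $m_K$ vertices $u\in X_K$ are \emph{paired} with distinct active colors $c(u)$. Every $u\in X_K$ picks a \emph{target} $x_u\in K$ as its label. If $x_u$ is colored, then $u$ proposes $\phi(x_u)$, and if $u$ is paired then $x_u$ also proposes $c(u)$. We say that $u$ \emph{fails} in the following cases. For each case we bound the expected number of occurrences under uniform labels.
\begin{itemize}
\item The target is uncolored, or is also picked by another vertex: at most $2|X_K|/|K|=O(\epsilon)$.
\item A neighbor of $u$ outside $K$ has the color $\phi(x_u)$: at most $2\epsilon\Delta/|K|=O(\epsilon)$.
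\item A neighbor of $x_u$ outside $K$ has the color $c(u)$: at most $b_K(c(u))\le1/10$.
\item One of the two proposals is also made by a neighbor, outside $K$, of the proposing vertex. A given vertex proposes a given color with probability at most $2/\Delta$, and this event depends on one label of its own group. So this is at most $8\epsilon$.
\end{itemize}
Thus the failure indicator of $u$ is bounded by a sum of terms of total expectation at most $1/8$. If $u$ does not fail, it takes the color $\phi(x_u)$. Its target then takes $c(u)$ if $u$ is paired, and becomes uncolored otherwise. The coloring stays proper, and the colors in each group stay distinct.

We choose the labels by Lemma~\ref{lem:partition}, with tests for the four bounds below. Primes denote values after the round. Let $\Phi_K=\sum_{c\text{ active}}(b_K(c)+16e_K/\Delta)$.
\begin{enumerate}
\item[(a)] If $P$ is the pool or the current set of active colors, its total load grows by at most $2e_K|P|/\Delta+\nb$. We impose this bound for the pool in Step~1 as well.
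\item[(b)] At most $m_K/8+\nb$ paired vertices fail. Each paired success lowers both $|X_K|$ and $a_K$ by one, so $m_K'\le m_K/8+\nb$.
\item[(c)] The colors paired with failing vertices contribute at most $\Phi_K/8+\nb$ to $\Phi_K$. If all active colors are paired, this and (a) give $\Phi_K'\le\Phi_K/4+\nb$.
\item[(d)] For $w\in\cW$ we have $w(X')\le w(X)/8+\sum_K\frac{|X_K|}{|K|}w(K)+\nu$, since $X'$ consists of failing vertices and targets.
\end{enumerate}

By (a), the load of the pool grows by $O(J\epsilon)e_K+\nb\le e_K/200+\nb$ in total. A pool color must gain load at least $1/20$ to exceed $1/10$. So at most $e_K/10+\nb$ unused pool colors are inactive. The difference between $|X_K|$ and the number of unused pool colors never changes. By \eqref{eq:trial}, at all times
\begin{equation}\label{eq:account}
|X_K|\le Q_0+a_K-\lambda_K-0.4\,e_K+\nb.
\end{equation}
By (b), we have $m_K\le Q_0/2$ from round $J$ on. With \eqref{eq:account}, this gives $|X_K|\le2Q_0$ from round $J$ on. Iterating (d) over the last $J$ rounds proves part ii) of the lemma. The next step only shrinks $X$.

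\paragraph{Step 3: The Last Active Colors.}
Only the groups with $|X_K|>Q_0/2$ take part. In such a group, all active colors were paired in each of the last $J$ rounds, and $a_K\le Q_0/2$. After round $J$ we had $\Phi_K\le\lambda_K+e_K+\nb$. So by (c), we now have $\Phi_K\le\eta^4(\lambda_K+e_K)+\nb$.

Use Lemma~\ref{lem:inject} to offer the active colors to distinct vertices of $X_K$. Here the colors are the nodes and the vertices are the labels. A vertex takes the color offered to it, unless a neighbor outside $K$ has that color or is offered it too. The expected number of such conflicts for $K$ is at most
\[
\sum_{c\text{ active}}\Big(\frac{2}{Q_0}|K|b_K(c)+\frac{4}{Q_0^2}|K|e_K\Big)\le\Phi_K/\eta^2.
\]
So all but $\eta^2(\lambda_K+e_K)+\nb$ active colors are taken. With \eqref{eq:account}, this gives $|X_K|\le Q_0-e_K/4+\nb$, which is part i). Each round takes $O(1)$ passes and $J=O(\log\log\Delta)$. This proves Lemma~\ref{lem:dense}.\qed

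\subsection{Putting the Parts Together}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Compute the decomposition of Lemma~\ref{lem:acd}, and color $\Vs$ by Theorem~\ref{thm:sparse}. Let $A$ be the multigraph of edges between different groups, with the budget $d_v=\deg_A(v)+\Delta^{1-\kappa}\le3\epsilon\Delta$. Compute $\cG$ by Lemma~\ref{lem:leftover} with $\mu=\eta$. Let $\cW$ contain the weights $g_v^2/\Lambda^4$ and the restriction of $d/\Delta$ to each union of groups. Apply Lemma~\ref{lem:dense}.

Let $\theta=\sqrt\epsilon$. By part ii) and Lemma~\ref{lem:leftover}, after $\nu$ deferrals $d'_v=6\eta d_v$ is a budget on $X$. It lies between $\Delta^{1-2\kappa}$ and $\theta Q_0$. Again by part ii), up to a negligible total excess, each group has
\[
\sum_{v\in X_K}\frac{d'_v}{\theta Q_0}\le\frac{18\eta^2|K|(e_K+\Delta^{1-\kappa})}{\theta Q_0}\le\frac{e_K}4+\Delta^{1-\kappa}.
\]
A group with $|X_K|\le Q_0/2$ satisfies \eqref{eq:slack}. By part i), the other groups violate it by $O(n/\Delta^\kappa)$ in total. After that many deferrals, $X$ is a $(Q_0,\sqrt\epsilon)$-instance on the reserved colors. Color it by Lemma~\ref{lem:recursion}.

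Undo the merging, giving both vertices of a pair the color of the merged vertex. We have a proper partial $(\Delta+1)$-coloring of $G$ with $O(n/\Delta^\kappa)$ uncolored vertices. Lemma~\ref{lem:cleanup} completes it. Each stage takes $O(\log\log\Delta)$ passes and $\tO(n)$ bits.
\end{proof}

\appendix

\section{Probabilistic and Algebraic Tools}\label{app:tools}

\paragraph{McDiarmid's Inequality.}
Let $S$ be a function of $m$ independent variables, and suppose that changing one variable changes $S$ by at most $a$. Then $\Pr[|S-\E S|\ge\lambda]\le2\exp(-2\lambda^2/(ma^2))$. Integrating gives $(\E(S-\E S)^{2\ell})^{1/2\ell}=O(a\sqrt{\ell m})$.

\paragraph{The Batson--Spielman--Srivastava Theorem~\cite{BSS}.}
Let $a_e\in\mathbb R^m$, let $S=\sum_ea_ea_e^T$, and let $\delta\in(0,1)$. There are numbers $s_e\ge0$, of which $O(m/\delta^2)$ are nonzero, such that $(1-\delta)S\preceq\sum_es_ea_ea_e^T\preceq(1+\delta)S$.

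\paragraph{Arithmetic.}
Stored numbers are rounded to $\poly\log n$ bits. The resulting errors are below any fixed inverse polynomial in $n$ and are absorbed in our bounds. Powers, inverses, and characteristic polynomials of rational matrices are computable in $\mathsf{NC}^2$, and hence bit by bit in polylogarithmic space; see~\cite{Cook}. So we can test semidefinite inequalities, and evaluate the matrix $R$ of Lemma~\ref{lem:leftover}, without storing a dense matrix.

\paragraph{Merge and Reduce.}
Cut the stream into buffers, viewed as the leaves of a binary tree of depth $O(\log n)$. Once the summaries of two siblings are known, replace their union by a summary of the size of one buffer. Only $O(\log n)$ summaries are stored at a time, and each item passes through $O(\log n)$ reductions.

\begin{proof}[Proof of Lemma~\ref{lem:sample}]
Let $\delta'=\delta/\Theta(\log n)$. Given a stored set of items, draw $O(\ell/\delta'^2)$ of them in proportion to mass, and share the total mass equally among the draws. By McDiarmid's inequality and a union bound, some outcome preserves all sums within $\delta'$ times the total mass. We find one by exhaustive search and use it as the reduction. Each level of the tree adds an error of at most $\delta'M$.
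\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sparsify}]
When an edge $e=uv$ of weight $b_e$ arrives, we choose a power of two $\alpha_e\in[1/(4\sqrt n),4\sqrt n]$. We add $b_e\alpha_e$ to a counter $c_u$ and $b_e/\alpha_e$ to $c_v$. As in online load balancing~\cite{AAFPW}, we choose $\alpha_e$ to minimize $\Psi=\sum_v(3/2)^{c_v/4}$.

The vector $x=\sum_{j\ge0}(B/2)^j\one$ has entries in $[1,2\sqrt n]$ and satisfies $Bx\le2x$. So choosing $\alpha_e$ within a factor $2$ of $x_v/x_u$ would charge each vertex at most $4$ in total. We compare our choices with these. We have $(3/2)^{z/4}-1\le z/8$ for $z\in[0,4]$, and counters only grow. Hence the total increase of $\Psi$ is at most half of its final value. So $\Psi\le2|U|$ and all $c_v=O(\log n)$.

Let $a_e$ have entry $\sqrt{b_e\alpha_e}$ at $u$ and $\sqrt{b_e/\alpha_e}$ at $v$. Then $\sum_ea_ea_e^T=B+\diag(c)$ has norm $O(\log n)$. Run merge and reduce on these vectors, using the theorem of~\cite{BSS} with accuracy $\delta/\Theta(\log^2n)$. The result is within $\delta/2$ of $B+\diag(c)$ in norm. Let $B'$ be its off-diagonal part.
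\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:round}]
By McDiarmid's inequality, $w(L)$ exceeds its expectation by $n/\Delta^{0.1}$ with probability at most $2\exp(-2n/\Delta^{0.3})$. A union bound over the small family shows that a good outcome exists. We find it by exhaustive search.
\end{proof}

\section{Proof of the Decomposition Lemma}\label{app:acd}

\paragraph{Almost-Cliques.}
Let $\zeta=\epsilon^2/12$. Apply Lemma~\ref{lem:sparsify} with $\delta=\zeta$ to the adjacency matrix of $G$ divided by $\Delta$. Call $S\subseteq V$ a \emph{candidate} if $|S|\le\Delta$ and $\one_S^TB'\one_S\ge(1-2\zeta)\Delta$. A set of at most $\Delta$ vertices with at least $(1-\zeta)\Delta^2$ ordered adjacent pairs is a candidate. Conversely, a candidate has at least $(1-3\zeta)\Delta^2$ such pairs.

The \emph{core} of a candidate $S$ consists of its vertices with at least $(1-\epsilon/2)\Delta$ neighbors in $S$. By Markov's inequality, the core has at least $(1-\epsilon/2)\Delta$ vertices. So each core vertex has at least $(1-\epsilon)\Delta$ neighbors in the core.

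Greedily choose a maximal family of candidates whose pairwise intersections have size at most $\Delta/2$. Their cores are disjoint, since a common vertex would have more than $\Delta$ neighbors. So the family has $O(n/\Delta)$ members and fits in memory. One more pass finds the cores. Let $\Vs$ be the set of vertices in no core. Every candidate shares more than $\Delta/2$ vertices with a member of the family, and so it meets a core. Hence $N(z)\cap\Vs$ is never a candidate, which proves the first property.

\paragraph{Merging Pairs.}
Consider a core with $m$ vertices and $\operatorname{ext}$ outgoing edges. Each of its vertices has at most $\epsilon\Delta$ neighbors outside and at most $\epsilon\Delta$ non-neighbors inside. Let $a$ be the average number of non-neighbors inside, which one pass computes. Averaging the degrees gives $m+\operatorname{ext}/m\le\Delta+1+a$.

We find $s=\lceil2a\rceil$ disjoint non-adjacent pairs, in all cores in parallel. While we have fewer than $2a$ pairs, at least $ma/2-4a\epsilon\Delta\ge ma/4$ non-edges avoid them. Number the vertices of the core, and classify the pairs $\{i,j\}$ of unmatched vertices by $i+j$ modulo $m$. Each class is a matching, and some class contains at least $a/4$ non-edges. One pass with $m$ counters finds this class, and a second pass finds its non-edges. So eight repetitions suffice.

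Merging the $s$ pairs gives a group with $|K|=m-s\ge(1-4\epsilon)\Delta$, and the second property follows. Also $\operatorname{ext}/|K|-\operatorname{ext}/m\le\epsilon\Delta s/|K|\le s/2$. Hence $|K|+\operatorname{ext}/|K|\le\Delta+1+a-s/2\le\Delta+1$.\qed

\section{Proof of the Clean-up Lemma}\label{app:cleanup}

Let $U$ be the uncolored set, $k=\lceil\Delta^{\kappa/16}\rceil$, and $\delta=k^{-4}$. We color all but $O(|U|/k)$ vertices of $U$ in $O(1)$ passes. After $O(1)$ repetitions we have $|U|\le n/\Delta$. We then store all edges incident to $U$ and finish greedily.

\paragraph{Optimizing in One Pass.}
Suppose each $v\in U$ has a set of streamed outgoing arcs. A \emph{choice} $z$ is an order or a labeling of $U$, and it marks some of the arcs. Let $f_v(z)$ be the fraction of the arcs of $v$ that are marked. Consider an objective $\sum_v(Cf_v(z)-c_v(z))^+$, summed over a known set of vertices that have arcs, where $0\le C\le2$ and the $c_v$ are known.

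The objective is the maximum over subsets $S$ of $\sum_{v\in S}(Cf_v(z)-c_v(z))$. Give the arcs of each vertex equal masses of total $1$, and apply Lemma~\ref{lem:sample} with one function for each pair $(z,S)$. This uses $\tO(|U|k^8)=\tO(n)$ bits. It lets us minimize the objective within $4\delta|U|$.

\paragraph{The Invariant.}
We fix an order on $U$, maintain a partition of the colors into palettes, and assign each vertex one palette. Some vertices are dropped until the next repetition. Let $s_v$ be the size of the palette of $v$, minus the number of colored neighbors of $v$ whose color lies in it. Let $p_v$ be the number of earlier neighbors that have the same palette and are not dropped. With $\mu_j=2^{-j}/k$, the invariant at level $j$ is
\[
s_v>(1+\mu_j)p_v.
\]
One pass checks it, and we drop the vertices that violate it. When all palettes are single colors, the invariant forces $s_v=1$ and $p_v=0$. Every remaining vertex can then take its color.

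\paragraph{Choosing the Order.}
At level $0$ there is one palette, and $s_v\ge\deg_U(v)+1$. So the invariant holds if $\deg_U(v)<k$ or $p_v\le(1-1/k)\deg_U(v)$. Minimize $\sum_v(p_v/\deg_U(v)-1+2/k)^+$ over all orders, where the sum is over the vertices with $\deg_U(v)\ge k$. In a random order, $p_v$ is uniform in $\{0,\dots,\deg_U(v)\}$, so the expected value is at most $6|U|/k^2$. We thus find an order of value at most $7|U|/k^2$. Each violating vertex contributes at least $1/k$, so at most $7|U|/k$ vertices are dropped.

\paragraph{Refining the Palettes.}
Split each palette into $k$ nearly equal pieces. One pass computes the values $s_{v,b}$ for the pieces $b$ of the palette of $v$. They sum to $s_v$. Given a choice of pieces, let $p_{v,b}$ count the neighbors among those counted by $p_v$ that choose $b$. Suppose the vertices choose in order. By the invariant and averaging, each $v$ has a piece with
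\[
s_{v,b}-(1+\mu_{j+1})p_{v,b}>\mu_{j+1}p_v/k.
\]
So among the choices $b(\cdot)$ with all $s_{v,b(v)}>0$, the objective
\[
\sum_{v:\,p_v\ge1}\Big((1+\mu_{j+1})\frac{p_{v,b(v)}}{p_v}-\frac{s_{v,b(v)}}{p_v}+\frac{\mu_{j+1}}k\Big)^+
\]
has minimum zero. We find such a choice of value at most $4\delta|U|$. A vertex that violates the new invariant has $p_v\ge1$ and contributes at least $\mu_{j+1}/k$. So $O(2^j|U|/k^2)$ vertices are dropped. After $O(1/\kappa)$ levels all palettes are single colors.\qed

\end{document}
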